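# Simple sofic Kazhdan groups from minimal subshifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite simple group with property (T) that is sofic but not locally embeddable into finite groups (LEF). This disproves a conjecture of Hayes and Kunnawalkam Elayavalli, and answers Ozawa's question on simple Kazhdan groups. Every finitely generated LEF group embeds in such a group, and also in a simple Kazhdan group that is a limit of finite alternating groups. The main tool is a criterion for property (T) of groups of piecewise translations of a subshift.

## 1. Introduction

A countable group is *sofic* if it embeds in a metric ultraproduct of finite symmetric groups with their normalized Hamming metrics. It is *LEF* if every finite part of its multiplication table embeds in a finite group. LEF groups are sofic, and sofic groups are hyperlinear. A *Kazhdan group* is a countable group with property (T); it is automatically finitely generated.

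Property (T) strongly constrains finite approximations, and it underlies the first construction of a nonsofic group [OAI]. We settle two problems about the extent of this constraint.

**Question** (Ozawa; see [Oz] and [P, §9]). Can an infinite simple Kazhdan group be hyperlinear, or even sofic?

**Conjecture** (Hayes–Kunnawalkam Elayavalli [HK]; see [AT, §1]). Every sofic group has a sofic embedding whose centralizer acts ergodically on the associated Loeb space.

Alekseev and Thom proved that a Kazhdan group with such an embedding is LEF [AT, main theorem]. The conjecture therefore predicts that every sofic Kazhdan group is LEF.

### Previous results

- Thom [T] constructed a sofic Kazhdan group that is not residually finite. It is LEF and is not simple.
- Thom also found a hyperlinear Kazhdan group that is not LEF. Burton and Juschenko [BJ] have shown that it is not sofic.
- There are sofic groups that are not limits of amenable groups [C], and Thompson's simple groups are sofic [CJM]. These groups are not Kazhdan.
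- Infinite simple Kazhdan groups include certain Kac–Moody lattices [CR] and higher Brin–Thompson groups [FSS]. The latter are topological full groups whose defining actions preserve no probability measure.
- Minimal ℤ-subshifts give finitely generated simple LEF groups [Mat, GM]. Every finitely generated residually finite group embeds in a finitely generated simple LEF group [KS]. These results do not give property (T).

We know of no earlier sofic Kazhdan group that is not LEF, simple or otherwise, and of no published answer to Ozawa's question. We recall an informal proposal for that question, for which we cannot give a reference, using elementary matrices over the crossed-product ring of a minimal ℤ-subshift. Groups of that kind are LEF, and they are not used here.

### New results

**Theorem A.** *Every finitely generated LEF group $H$ embeds in infinite simple Kazhdan groups $G^{(0)}$ and $G^{(1)}$ such that:*

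1. *$G^{(0)}$ is a limit of finite alternating groups in the space of marked groups, and so is LEF;*
2. *$G^{(1)}$ is sofic and is not LEF.*

**Corollary B.** *Ozawa's question has a positive answer, and the Hayes–Kunnawalkam Elayavalli conjecture is false.*

The corollary follows from Theorem A(2) and the theorem of Alekseev and Thom. We do not claim that $G^{(1)}$ is finitely presented.

### Method

Our starting point is the idea of Jeong, Kang, Kim and Park [JKKP]. They label the edges of a line by a point of a minimal subshift and form the algebra generated by the resulting partial translations. Minimality makes the algebra simple, while an invariant measure keeps it finite.

We replace the line by the Cayley graph of a Kazhdan group, and the algebra by a group of piecewise translations. Minimality again gives simplicity, and finite models of the invariant measure give soficity. These steps follow known patterns for topological full groups [Mat, N, E, Ma].

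The new step is Theorem 3, which derives property (T) from a rigidity condition on the labelling. Its proof borrows the splitting into equal, adjacent and disjoint pairs from Kaluba–Kielak–Nowak [KKN], and the compression of transpositions from Olshanski [Ol].

### Results quoted

**(Q1)** A countable group is Kazhdan if and only if every 1-cocycle into a unitary representation is bounded, equivalently a coboundary. Conditionally negative definite functions on a Kazhdan group are bounded [BHV, Chapter 2].

**(Q2)** A finitely generated group that is not Kazhdan has a 1-cocycle into a unitary representation that is not a pointwise limit of coboundaries [S].

**(Q3)** If $R$ is a finitely generated unital ring, then $\mathrm{EL}_3(R)$ is Kazhdan [EJ], and the pair $(R^2\rtimes \mathrm{EL}_2(R),R^2)$ has relative property (T) [K]. Consequently $R^3\rtimes\mathrm{EL}_3(R)$ is Kazhdan: every cocycle is bounded on $\mathrm{EL}_3(R)$ and on the coordinate planes of $R^3$, hence is bounded.

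**(Q4)** A countable group is sofic if it has maps $g\mapsto g^{(k)}$ into finite symmetric groups such that, in normalized Hamming distance, $d((gh)^{(k)},g^{(k)}h^{(k)})\to0$ for all $g,h$ and $\liminf_k d(g^{(k)},1)>0$ for all $g\ne1$ [ES].

## 2. The groups

Let a countable group $\Gamma$ act on a Cantor set $X$. Throughout Sections 2 and 3 we assume:

- **(A1)** There is a finite family $\mathcal U$ of clopen sets whose translates generate the Boolean algebra of clopen sets. Equivalently, $X$ is a $\Gamma$-subshift.
- **(A2)** Every clopen set has the form $V\sqcup\gamma V$ with $V$ clopen and $\gamma\in\Gamma$.

We call $X\times\{i\}$ the $i$th *sheet* of $X\times\mathbb N$. For $\gamma\in\Gamma$, let $\gamma_i$ act as $\gamma$ on sheet $i$ and trivially elsewhere. These maps form a group $\Gamma_i$.

For a finitely supported permutation $\sigma$ of $\mathbb N$ and a clopen set $U$, put
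$$
\sigma^U(x,i)=\begin{cases}(x,\sigma i)&x\in U,\\ (x,i)&x\notin U.\end{cases}
$$
We identify $\sigma$ with $\sigma^X$ and write $\tau_{ij}^U=(i\,j)^U$. For $I\subseteq\mathbb N$, let $\mathrm{Sym}(I)$ be the group of finitely supported permutations of $I$, and define
$$
\Lambda_I=\langle \mathrm{Sym}(I),\ \Gamma_i\ (i\in I)\rangle,\qquad
G_I=\langle \Lambda_I,\ \mathrm{Sym}(I)^U\ (U\text{ clopen})\rangle .
$$
If $I\cap J=\emptyset$, then $G_I$ and $G_J$ commute. For $I=[m]=\{1,\dots,m\}$ we write $\Lambda_m$ and $G_m=G_m(X)$.

**Lemma 1.** *If $|I|\ge5$ and $i\neq j$ lie in $I$, then $G_I$ is generated by $\Lambda_I$ and the elements $\tau_{ij}^U$ with $U\in\mathcal U$.*

*Proof.* It suffices to treat $I=[m]$. Let $G'$ be the subgroup they generate, and consider the clopen sets $U$ with $\mathrm{Alt}(m)^U\le G'$. This family contains $\mathcal U$ and is closed under complements. It is $\Gamma$-invariant, by conjugation with $\gamma_1\cdots\gamma_m$. It is closed under intersections, because $[\sigma^U,\rho^V]=[\sigma,\rho]^{U\cap V}$ and $\mathrm{Alt}(m)$ is perfect. By (A1) it contains every clopen set.

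Now write $U=V\sqcup\gamma V$. Conjugating $((12)(34))^V$ by $\gamma_3\gamma_4$ gives $\tau_{12}^V\tau_{34}^{\gamma V}$. Multiplying by $((12)(34))^{\gamma V}$ gives $\tau_{12}^U$. Thus $\tau_{12}^U\in G'$. ∎

**Proposition 2.** *If $\Gamma$ is perfect, the action is minimal and $m\ge5$, then $G_m$ is infinite and simple.*

*Proof.* The group has infinite orbits, so it is infinite. Let $N$ be a nontrivial normal subgroup. There are $g\in N$ and a nonempty clopen set $O=W\times\{1\}$ with $gO\cap O=\emptyset$. If $f,f'\in G_m$ are supported in $O$, then
$$[f,f']=[[f,g],f']\in N .$$

Fix $x\in X$. By minimality there are $\gamma(1),\dots,\gamma(5)\in\Gamma$ and a clopen neighbourhood $V$ of $x$ such that the sets $\gamma(i)V$ are disjoint subsets of $W$. The element
$$h=\prod_{i=2}^5\tau_{1i}^{\gamma(i)V}\cdot\prod_{i=1}^5\gamma(i)_i$$
maps $V\times[5]$ into $O$. For every clopen $U\subseteq V$, the perfect group $h\,\mathrm{Alt}(5)^Uh^{-1}$ is supported in $O$, so it lies in $N$. Compactness and normality now give $\mathrm{Alt}(m)^U\le N$ for every clopen $U\subseteq X$.

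In particular $\mathrm{Alt}(m)\le N$, so the commuting groups $\Gamma_i$ all have the same image in $G_m/N$. This image is abelian and perfect, hence trivial. Therefore $\tau_{12}^{V}$ and $\tau_{12}^{\gamma V}$ have the same image, for all clopen $V$ and all $\gamma$. By (A2), every $\tau_{12}^U$ lies in $N$. Thus $N=G_m$. ∎

## 3. A criterion for property (T)

Let $\mathcal K(X)$ be the compact space of closed subsets of $X$, including the empty set. Let $\mathcal K_2(X)$ consist of those with at least two points. For $U$ clopen put
$$D_U=\{S\in\mathcal K(X): S\cap U\neq\emptyset,\ S\cap U^c\neq\emptyset\}.$$
These countably many sets have union $\mathcal K_2(X)$.

**Definition.** The action is *rigid* if every $\Gamma$-invariant Borel measure on $\mathcal K_2(X)$ that is finite on each $D_U$ has finite total mass.

**Theorem 3.** *Assume (A1) and (A2). If $\Gamma$ is Kazhdan and the action is rigid, then $G_m$ is Kazhdan for all sufficiently large $m$.*

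*Proof.* Suppose that $G_m$ is not Kazhdan for infinitely many $m\geq5$. We will construct a nonzero cocycle on $G_{\mathbb N}$ and then use rigidity to show that it vanishes. Cocycles satisfy $b(gh)=b(g)+\pi(g)b(h)$.

**Step 1: a normalized cocycle on $G_m$.** Fix such an $m$. The group $\Lambda_m$ is Kazhdan, and $G_m$ is finitely generated by Lemma 1. By (Q1) and (Q2), there is a cocycle into a unitary representation $\pi$ that vanishes on $\Lambda_m$ and is not a limit of coboundaries.

By Lemma 1, the cocycles into $\pi$ vanishing on $\Lambda_m$ form a Hilbert space with squared norm $\sum_{U\in\mathcal U}\|b(\tau_{12}^U)\|^2$. Convergence in this norm implies pointwise convergence. So we can choose a unit vector $b$ in this space orthogonal to the coboundaries of all $\Lambda_m$-fixed vectors. It satisfies
$$b(\lambda g\lambda^{-1})=\pi(\lambda)b(g)\qquad(\lambda\in\Lambda_m).\tag{1}$$

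Put $v_{ij}=\sum_{U\in\mathcal U}b(\tau_{ij}^U)$. For an involution $s$ we have $\pi(s)b(s)=-b(s)$. The orthogonality condition therefore says that $v_{12}$ is orthogonal to all $\Lambda_m$-fixed vectors.

Let $\Pi_i$ be the projection onto the $\Gamma_i$-fixed vectors, and let $\Pi=\Pi_1\cdots\Pi_m$. Averaging over $\mathrm{Sym}(m)$ gives $\sum_{i<j}\Pi v_{ij}=0$. By (1), $\Pi_lv_{ij}=v_{ij}$ for $l\notin\{i,j\}$. Taking the inner product with $v_{12}$ and using symmetry, we get
$$
\|\Pi v_{12}\|^2+2(m-2)\langle\Pi_1v_{13},v_{12}\rangle+\binom{m-2}{2}\langle v_{34},v_{12}\rangle=0.\tag{2}
$$

If $s,s'$ are commuting involutions, then $(1-\pi(s))b(s')=(1-\pi(s'))b(s)$. Hence
$$
\langle b(s'),b(s)\rangle=\tfrac12\langle(1-\pi(s))b(s'),b(s)\rangle=\tfrac14\|(1-\pi(s'))b(s)\|^2 .
$$
So the last term of (2) is nonnegative. Since $\|v_{ij}\|^2\le|\mathcal U|$, equation (2) yields
$$
\langle\Pi_1v_{13},v_{12}\rangle\le0,\qquad
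\sum_{U,V\in\mathcal U}\|(1-\pi(\tau_{34}^V))b(\tau_{12}^U)\|^2=O(1/m).
$$

**Step 2: passage to the limit.** Take an ultraproduct of these representations as $m\to\infty$. By Lemma 1, the values of the cocycles at any fixed $g\in G_{\mathbb N}$ are bounded independently of $m$. We obtain a unitary representation $(\pi,\mathcal H)$ of $G_{\mathbb N}$ and a cocycle $b$ vanishing on $\Lambda_{\mathbb N}$.

Since $\Gamma$ is Kazhdan, it has a spectral gap that is uniform over all representations. So the ultraproduct of the projections $\Pi_1$ is the projection onto the $\Gamma_1$-fixed vectors of $\mathcal H$. Keeping the same notation, we have (1) for $\lambda\in\Lambda_{\mathbb N}$, and
$$\sum_{U\in\mathcal U}\|b(\tau_{12}^U)\|^2=1,\tag{3}$$
$$\pi(\tau_{34}^V)b(\tau_{12}^U)=b(\tau_{12}^U)\qquad(U,V\in\mathcal U),\tag{4}$$
$$\langle\Pi_1v_{13},v_{12}\rangle\le0.\tag{5}$$

**Step 3: localization to finitely many sheets.** For finite $I$, let $\mathcal H_I$ be the space of $G_{\mathbb N\setminus I}$-fixed vectors, and let $P_I$ be the projection onto it. This projection commutes with $\pi(G_I)$. We claim that
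$$P_JP_I=P_{I\cap J},\qquad b(G_I)\subseteq\mathcal H_I,\qquad P_\emptyset b=0.\tag{6}$$

Let $\xi\in\mathcal H_I$. Choose $\sigma_n\in\mathrm{Sym}(\mathbb N\setminus J)$ moving $I\setminus J$ into $\{n,n+1,\dots\}$, and let $\eta$ be a weak limit point of $\pi(\sigma_n)\xi$. Each element of $G_{\mathbb N\setminus(I\cap J)}$ involves only finitely many sheets, so it fixes $\pi(\sigma_n)\xi$ for large $n$. Thus $\eta\in\mathcal H_{I\cap J}$. Since $P_J\pi(\sigma_n)=P_J$, we get $P_J\xi=P_J\eta=\eta$. This proves the first claim.

By (1), (4) and Lemma 1, we have $b(\tau_{ij}^U)\in\mathcal H_{\{i,j\}}$ for $U\in\mathcal U$. Applying Lemma 1 again gives $b(G_I)\subseteq\mathcal H_I$ when $|I|\ge5$. Every finite set is the intersection of two finite sets of size at least five. So the second claim follows from the first.

Finally, $P_\emptyset b$ is a homomorphism into a vector space. It vanishes on $\Lambda_{\mathbb N}$ and on elements of finite order, so it is zero.

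**Step 4: commuting projections.** Write $P=P_{\{1\}}$. For every clopen set $U$ define
$$E(U)=P\pi(\tau_{1j}^U)P,\qquad w_U=-Pb(\tau_{1j}^U).$$
These do not depend on $j\ge2$, since $P\pi(g)=\pi(g)P=P$ for $g\in G_{\mathbb N\setminus\{1\}}$. We regard $E(U)$ as a self-adjoint operator on $\mathcal H_{\{1\}}$ and put $F(U)=1-E(U)$. Conjugation by $\gamma_1\gamma_j$ gives
$$\pi(\gamma_1)E(U)\pi(\gamma_1)^{-1}=E(\gamma U),\qquad \pi(\gamma_1)w_U=w_{\gamma U}.\tag{7}$$

Let $j,k\geq 2$ be distinct and let $\xi\in\mathcal H_{\{1,k\}}$. By (6),
$$P\pi(\tau_{1j}^U)\xi=P\pi(\tau_{1j}^U)P_{\{1,j\}}\xi=E(U)P\xi .$$
It follows that
$$P\pi(\tau_{1j}^U\tau_{1k}^V)P=E(U)E(V),\qquad -Pb(\tau_{1j}^U\tau_{1k}^V)=w_U+E(U)w_V.\tag{8}$$

We now use three relations in $G_{\mathbb N}$.

(a) We have $\tau_{12}^U\tau_{13}^U=\tau_{23}^U\tau_{12}^U$, and $Pb(\tau_{23}^U)=0$ by (6). So (8) gives $E(U)^2=E(U)$ and $E(U)w_U=0$.

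(b) For disjoint $U,V$ we have $\tau_{12}^U\tau_{13}^V=\tau_{13}^V\tau_{12}^U=\tau_{23}^V\tau_{12}^{U\cup V}\tau_{23}^V$. So (8) gives
$$E(U)E(V)=E(V)E(U)=E(U\cup V),\qquad F(V)w_U=F(U)w_V .$$

(c) We have $\tau_{12}^{U^c}=\tau_{12}^U\cdot(12)$, so $w_{U^c}=w_U$.

By (a) and (b), after splitting into disjoint pieces, the $F(U)$ are commuting projections with $F(\emptyset)=0$ and $F(U\cup V)=F(U)\vee F(V)$ for all $U,V$.

Given a character $\chi$ of the unital $C^*$-algebra they generate, let $S_\chi$ be the complement of the union of all $U$ with $\chi(F(U))=0$. By compactness, $\chi(F(U))=1$ exactly when $U$ meets $S_\chi$. The spectral theorem therefore gives a projection-valued Borel measure $\mathbf E$ on $\mathcal K(X)$ with
$$F(U)=\mathbf E(\{S:S\cap U\ne\emptyset\}).$$
It is $\Gamma$-equivariant by (7). By (a) and (c), $\mathbf E(D_U)w_U=w_U$.

**Step 5: gluing the vectors $w_U$.** We claim that for all clopen $U,V$,
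$$\mathbf E(D_U\cap D_V)w_U=\mathbf E(D_U\cap D_V)w_V.\tag{9}$$

Let $\mathcal P$ be the partition generated by $U$ and $V$. For $\mathcal S\subseteq\mathcal P$, let $Z_{\mathcal S}$ be the spectral projection of the closed sets that meet exactly the atoms in $\mathcal S$. Then $\mathbf E(D_U\cap D_V)$ is the sum of those $Z_{\mathcal S}$ for which each of $U,U^c,V,V^c$ contains an atom of $\mathcal S$.

Fix such an $\mathcal S$. By (b), $Z_{\mathcal S}w_A=Z_{\mathcal S}w_B$ whenever $A$ and $B$ are disjoint clopen sets that each contain an atom of $\mathcal S$. Choose atoms $A,B\in\mathcal S$ with $A\subseteq U^c$ and $B\subseteq V^c$. They are equal or disjoint, so
$$Z_{\mathcal S}w_U=Z_{\mathcal S}w_A=Z_{\mathcal S}w_B=Z_{\mathcal S}w_V.$$
This proves (9).

By (9), the finite measures $\|\mathbf E(\cdot)w_U\|^2$ on the sets $D_U$ agree on overlaps. They define a Borel measure $\theta$ on $\mathcal K_2(X)$, which is invariant by (7). By rigidity, $\theta$ is finite.

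Partition $\mathcal K_2(X)$ into Borel sets $B_n\subseteq D_{W_n}$, with $W_n$ clopen. Since $\theta$ is finite, the orthogonal series
$$\Omega=\sum_n\mathbf E(B_n)w_{W_n}$$
converges. By (9), $\mathbf E(D_U)\Omega=w_U$ for every $U$. These equations determine $\Omega$ uniquely in the range of $\mathbf E(\mathcal K_2(X))$. Hence (7) shows that $\Omega$ is fixed by $\Gamma_1$.

**Step 6: the contradiction.** Put $w=\sum_{U\in\mathcal U}w_U$. We have $\Pi_1v_{13}\in\mathcal H_{\{1,3\}}$ and $v_{12}\in\mathcal H_{\{1,2\}}$, and $\Pi_1$ commutes with $P$. So (6) gives
$$\langle\Pi_1v_{13},v_{12}\rangle=\|\Pi_1w\|^2.$$
By (5), $\Pi_1w=0$. Therefore
$$0=\langle w,\Omega\rangle=\sum_{U\in\mathcal U}\langle\mathbf E(D_U)\Omega,\Omega\rangle=\sum_{U\in\mathcal U}\|w_U\|^2.$$

Fix $U\in\mathcal U$. By (6), $\langle b(\tau_{12}^U),b(\tau_{13}^U)\rangle=\|w_U\|^2=0$. By (1), the three vectors $b(\tau_{ij}^U)$ with $1\le i<j\le3$ are then pairwise orthogonal and have the same squared norm $c$.

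On the finite group $\mathrm{Sym}(3)^U$ we can write $b(g)=\xi-\pi(g)\xi$. The operator
$$\Delta=\sum_{1\le i<j\le3}(1-\pi(\tau_{ij}^U))$$
has spectrum in $\{0,3,6\}$, so $\Delta^2\ge3\Delta$. Thus
$$3c=\|\Delta\xi\|^2\ge3\langle\Delta\xi,\xi\rangle=\tfrac92c .$$
So $c=0$ for every $U\in\mathcal U$. This contradicts (3). ∎

## 4. Two rigid minimal subshifts

Let $H'$ be a finitely generated LEF group. Put
$$L=H'\times\langle t\rangle,\qquad R=\mathbb F_2[L],\qquad \Gamma=R^3\rtimes\mathrm{EL}_3(R),$$
where $t$ has infinite order. The group $\Gamma$ is perfect, by the elementary commutator relations, and Kazhdan, by (Q3).

The compact group $\mathbb F_2^L$ is a left $R$-module under $(hx)(l)=x(h^{-1}l)$, and it contains $R$ as a dense submodule. So $\Gamma$ acts on
$$X_0=(\mathbb F_2^L)^3$$
by the affine maps $x\mapsto gx+v$. This action preserves the Haar probability measure $\mu$.

Let $e_1,e_2,e_3$ be the standard basis of $R^3$, and let $e_{ij}(r)$ denote the elementary matrices. Recall that $\mathrm{diag}(r,r^{-1})\in\mathrm{EL}_2(R)$ for every unit $r$ (Whitehead's lemma).

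For $x=(x^1,x^2,x^3)\in X_0$ and $j\in\mathbb Z$, write $x_j=x^1(t^j)$. Define
$$C_j=\{x:x_j=1\},\qquad U_j=\{x:\min\{i\ge0:x_{j+i}=1\}\text{ exists and is even}\}.$$
Let $a\in\Gamma$ be translation by $e_1$, which flips the digit $x_0$. Let $d=\mathrm{diag}(t,1,t^{-1})\in\Gamma$. Modulo null sets,
$$dU_j=U_{j+1},\qquad aU_1=U_1,\qquad aC_0=C_0^c,\qquad U_0=C_0\cup U_1^c.\tag{10}$$
In particular
$$U_0\,\triangle\,aU_0=U_1.\tag{11}$$

Let $\mathcal B_0$ be the clopen algebra of $X_0$, viewed inside the measure algebra of $\mu$. Let $\mathcal B_1$ be the Boolean subalgebra of the measure algebra generated by $\mathcal B_0$ and the translates of $U_0$. Let $X_1$ be the Stone space of $\mathcal B_1$. There is an equivariant continuous surjection $p:X_1\to X_0$, and (10) and (11) hold exactly for the corresponding clopen subsets of $X_1$.

The boundary of $U_0$ in $X_0$ is the null set $\{x:x_j=0\text{ for all }j\ge0\}$. Hence every element of $\mathcal B_1$ has a representative with null boundary. It follows that:

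$(*)$ *Every nonzero element of $\mathcal B_1$ contains a nonzero element of $\mathcal B_0$.*

In particular $\mathcal B_1$ is countable and atomless, so $X_1$ is a Cantor set.

**Lemma 4.** *The actions on $X_0$ and $X_1$ are minimal and satisfy (A1) and (A2). No nonidentity element of $\Gamma$ fixes a nonempty open set pointwise.*

*Proof.* Since $R^3$ is dense in $X_0$, finitely many translates of any nonempty clopen set cover $X_0$. By $(*)$ the same holds in $X_1$. This proves minimality.

For $i\neq1$, composing the functional $x^1(1)$ with $e_{1i}(l^{-1})$ gives $x^1(1)+x^i(l)$. Permutation matrices also lie in $\mathrm{EL}_3(R)$. So the translates of $C_0$ generate $\mathcal B_0$. Thus (A1) holds with $\mathcal U=\{C_0\}$ for $X_0$, and with $\mathcal U=\{C_0,U_0\}$ for $X_1$.

Let $\gamma\in\Gamma$ have linear part $g$. For large $k$, the vector $g\,t^{-k}e_1$ is supported in $H'\times\{t^j:j<0\}$. So translation by $t^{-k}e_1$ preserves $\gamma^{-1}C_0$ and $\gamma^{-1}U_0$. Consequently it preserves any given $U\in\mathcal B_1$ once $k$ is large. It then interchanges $U\cap C_{-k}$ and $U\setminus C_{-k}$. This proves (A2).

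Suppose that $x\mapsto gx+v$ fixes a nonempty open subset of $X_0$ pointwise. Then $g-1$ vanishes on an open subgroup, which contains all three vectors $t^{-k}e_i$ for large $k$. So $g=1$, and then $v=0$. The statement for $X_1$ follows from $(*)$. ∎

**Proposition 5.** *Both actions are rigid.*

*Proof for $X_0$.* Let $M$ be the group of continuous homomorphisms $X_0\to\mathbb F_2$. It is identified with the row vectors $r\in R^3$ through $x\mapsto(\sum_i r_ix^i)(1)$. Transposition identifies $M\rtimes\mathrm{EL}_3(R)$ with $(R^{\rm op})^3\rtimes\mathrm{EL}_3(R^{\rm op})$, which is Kazhdan by (Q3).

Let $\theta$ be an invariant measure on $\mathcal K_2(X_0)$ that is finite on each $D_U$. For a closed set $S$, let $M_S\le M$ be the subgroup of functionals that are constant on $S$. Put
$$\psi(f)=\theta(D_{\ker f})=\int(1-\mathbf 1_{M_S}(f))\,d\theta(S)\qquad(f\in M).$$
The indicator of a subgroup is positive definite, so $\psi$ is conditionally negative definite. It is also $\mathrm{EL}_3(R)$-invariant. Hence $(f,g)\mapsto\psi(f)$ is conditionally negative definite on $M\rtimes\mathrm{EL}_3(R)$. By (Q1), $\psi\le\kappa$ for some constant $\kappa$.

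Let $M'\le M$ be a finite subgroup. If $M'\not\subseteq M_S$, then at least half of $M'$ lies outside $M_S$. Averaging $\psi$ over $M'$ gives
$$\theta(\{S:M'\not\subseteq M_S\})\le2\kappa .$$
Let $M'$ increase to $M$. Since $M$ separates points, $\theta$ has total mass at most $2\kappa$.

*Proof for $X_1$.* Let $\theta$ be an invariant measure on $\mathcal K_2(X_1)$ that is finite on each $D_U$. Let $\mathcal E$ be the invariant Borel set of those $S$ contained in a single fibre of $p$.

The restriction of $\theta$ to the complement of $\mathcal E$ pushes forward under $S\mapsto p(S)$ to an invariant measure on $\mathcal K_2(X_0)$ that is finite on each $D_U$. So this restriction is finite. It remains to show that $\theta(\mathcal E)=0$.

Put $A_j=\mathcal E\cap D_{U_j}$, and let $S\in A_0$. The set $C_0$ is a union of fibres and is contained in $U_0$, so $S$ is disjoint from $C_0$. By (10), $S\in A_1$. Thus $A_0\subseteq A_1$.

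The element $a$ preserves $A_1$, and every member of $aA_0$ is contained in $C_0$. Therefore
$$A_0\sqcup aA_0\subseteq A_1=dA_0 .$$
This gives $2\theta(A_0)\le\theta(A_0)<\infty$, so $\theta(A_0)=0$.

Two distinct points in a fibre are separated by a translate of $U_0$. So the countably many translates of $A_0$ cover $\mathcal E$, and $\theta(\mathcal E)=0$. ∎

By Proposition 2 and Theorem 3, we can fix $m\ge5$ such that
$$G^{(0)}=G_m(X_0)\qquad\text{and}\qquad G^{(1)}=G_m(X_1)$$
are infinite simple Kazhdan groups. Both contain $\Gamma$, acting diagonally on the $m$ sheets.

## 5. Finite models

**Proposition 6.** *The group $G^{(1)}$ is sofic, and $G^{(0)}$ is a limit of finite alternating groups.*

*Proof.* The group $L$ is LEF. So there are maps $\varphi_k:L\to L_k$ to finite groups that are multiplicative and injective on any given finite set once $k$ is large. Fix a finite symmetric generating set $\Sigma\ni1$ of $L$. We may assume that $\varphi_k(\Sigma)$ generates $L_k$.

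**Models of the action.** Extend $\varphi_k$ linearly to a map $R\to R_k=\mathbb F_2[L_k]$, and put $Y_k=R_k^3$. For $\gamma:x\mapsto gx+v$ in $\Gamma$, define
$$\gamma^{(k)}y=\varphi_k(g)y+\varphi_k(v)\qquad(y\in Y_k).$$
For fixed $\gamma,\delta$ and large $k$, these maps are permutations and $(\gamma\delta)^{(k)}=\gamma^{(k)}\delta^{(k)}$.

Define $\iota_k:Y_k\to X_0$ by $(\iota_ky)^i(l)=y^i(\varphi_k(l))$. Fix $\gamma$ and a finite set of coordinates. For large $k$, the points $\iota_k\gamma^{(k)}y$ and $\gamma\iota_ky$ agree on these coordinates for every $y$. Also, these coordinates of $\iota_k y$ are independent and uniform when $y$ is uniform in $Y_k$.

For each $U\in\mathcal B_1$ choose a representative with null boundary, clopen when $U\in\mathcal B_0$. Let $U^{(k)}$ be its preimage under $\iota_k$. For fixed $U,V\in\mathcal B_0$, fixed $\gamma$, and large $k$, we have
$$
\begin{gathered}
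|U^{(k)}|=\mu(U)|Y_k|,\qquad \gamma^{(k)}U^{(k)}=(\gamma U)^{(k)},\\
(U\cap V)^{(k)}=U^{(k)}\cap V^{(k)},\qquad (U^c)^{(k)}=Y_k\setminus U^{(k)}.
\end{gathered}\tag{12}
$$
A set with null boundary lies between two clopen sets whose measures are arbitrarily close. Hence, for $U,V\in\mathcal B_1$, the identities (12) hold up to $o(|Y_k|)$ points.

**Models of the groups.** Let $X$ be $X_0$ or $X_1$, and let $g\in G_m(X)$. There is a locally constant function $c_g:X\times[m]\to\Gamma\times[m]$ such that $g(x,i)=(\gamma x,j)$ whenever $c_g(x,i)=(\gamma,j)$. By the last assertion of Lemma 4, this function is unique. In particular, $c_{gh}$ is obtained from $c_g$ and $c_h$ by composing the pieces.

If $U\times\{i\}$ is the level set of $c_g$ in sheet $i$ with value $(\gamma,j)$, set
$$g^{(k)}(y,i)=(\gamma^{(k)}y,j)\qquad(y\in U^{(k)}).$$
The finitely many sets $U\times\{i\}$ partition $X\times[m]$, and so do their images $\gamma U\times\{j\}$. By (12), our formula therefore defines an injection outside a set of $o(|Y_k|)$ points. Extend this injection to a permutation of $Y_k\times[m]$.

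Applying (12) to a common refinement of the pieces gives $(gh)^{(k)}=g^{(k)}h^{(k)}$ outside a set of $o(|Y_k|)$ points.

If $g\neq1$, some piece has $(\gamma,j)\ne(1,i)$. By $(*)$ and Lemma 4, the corresponding $U$ contains a nonempty $V\in\mathcal B_0$ such that $j\neq i$ or $\gamma V\cap V=\emptyset$. So $g^{(k)}$ moves a proportion at least $\mu(V)/m-o(1)$ of the points. By (Q4), $G_m(X)$ is sofic.

**The case $X=X_0$.** Here (12) is eventually exact. So $g\mapsto g^{(k)}$ is eventually multiplicative and injective on every finite set.

The group $\Gamma$ is generated by $a$ and the matrices $e_{ij}(l)$ with $l\in\Sigma$. By Lemma 1, $G^{(0)}$ is generated by their copies on sheet 1, together with $\mathrm{Sym}(m)$ and $\tau_{12}^{C_0}$. The finite marked groups $Q_k$ generated by the images of these generators converge to $G^{(0)}$.

For large $k$, the group $Q_k$ contains $R_k^3\rtimes\mathrm{EL}_3(R_k)$ acting on each sheet separately. This action is transitive on $Y_k$, and the translates of $C_0^{(k)}$ separate points. The first paragraph of the proof of Lemma 1 now gives $\mathrm{Alt}(m)^{\{y\}}\le Q_k$ for every $y\in Y_k$.

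Thus $Q_k$ contains every 3-cycle whose points lie in three distinct sheets. These generate $\mathrm{Alt}(Y_k\times[m])$. Finally, $G^{(0)}$ is perfect, so the images of its generators are even for large $k$. Hence $Q_k=\mathrm{Alt}(Y_k\times[m])$ for large $k$. ∎

## 6. An obstruction to exact finite models

**Proposition 7.** *The group $G^{(1)}$ is not LEF.*

*Proof.* View $\Gamma$ as the diagonal subgroup of $G^{(1)}$, so that $\gamma\tau_{12}^U\gamma^{-1}=\tau_{12}^{\gamma U}$. Besides $a$ and $d$, consider the translation $a'$ by $e_2$ and the elements
$$d'=\mathrm{diag}(1,t,t^{-1}),\qquad u=e_{12}(1),\qquad z=\tau_{12}^{U_0}\neq1.$$
Matrix calculation gives
$$[d,d']=[d',a]=[d,a']=[a,a']=[u,a]=[u,dd']=1,\qquad ua'u^{-1}=aa'.\tag{13}$$
Equations (10) and (11) give
$$z^2=1,\qquad dzd^{-1}=z\,aza^{-1},\qquad [a,dzd^{-1}]=1.\tag{14}$$

If $G^{(1)}$ were LEF, some finite group would contain elements satisfying the finitely many relations (13) and (14), with $z\ne1$. We show that this is impossible. In such a finite group put
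$$a_j=d^jad^{-j},\qquad a'_j=(d')^ja'(d')^{-j},\qquad z_j=d^jzd^{-j}.$$

Conjugating $[a,a']=1$ by $d^i(d')^j$ gives $[a_i,a'_j]=1$ for all $i,j$. The elements $a_j$ and $a'_j$ are also the conjugates of $a$ and $a'$ by $(dd')^j$, which commutes with $u$. Hence
$$ua_iu^{-1}=a_i,\qquad ua'_ju^{-1}=a_ja'_j.$$
So $a_i$ commutes with both $a'_j$ and $a_ja'_j$. Thus all the $a_j$ commute with one another.

By (14), $z_{j+1}=z_j\,a_jz_ja_j^{-1}$, and $a$ commutes with $z_1$. By induction, $a$ commutes with $z_j$ for every $j\ge1$. Taking $j$ to be the order of $d$ shows that $a$ commutes with $z$. Then $dzd^{-1}=z^2=1$, so $z=1$. ∎

## 7. Proof of Theorem A

Let $H$ be a finitely generated LEF group. It embeds in an algebraic ultraproduct of finite symmetric groups. By doubling the permutation representations, we may represent its elements by even permutations.

Every even permutation is a commutator in the symmetric group [Or]. So each of finitely many generators of $H$ is a commutator in the ultraproduct. Let $H'$ be generated by the entries of these commutators. Then $H'$ is finitely generated and LEF, and $H\le[H',H']$.

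Carry out Section 4 with this $H'$. For $g,h\in H'$, Whitehead's lemma gives
$$
\mathrm{diag}([g,h],1)=\mathrm{diag}(g,g^{-1})\,\mathrm{diag}(h,h^{-1})\,\mathrm{diag}((hg)^{-1},hg)\in\mathrm{EL}_2(R).
$$
So $h\mapsto\mathrm{diag}(h,1,1)$ embeds $H$ in $\Gamma$, and hence in the infinite simple Kazhdan groups $G^{(0)}$ and $G^{(1)}$. Propositions 6 and 7 give the remaining assertions. ∎
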